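\documentclass[12pt,oneside]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\NNN}{\mathcal N}
\newcommand{\MMM}{\mathcal M}
\newcommand{\III}{\mathcal I}
\newcommand{\CCC}{\mathcal C}
\newcommand{\RRR}{\mathcal R}
\newcommand{\Msm}{\Phi_{\mathrm{sm}}}
\newcommand{\ep}{\varepsilon}
\newcommand{\down}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\compl}{compl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Res}{Res}
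\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\title[Complements on Fano contractions]{Complements on Fano contractions: from dimension to coregularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, up to a factor $2$, complements on a Fano contraction with standard coefficients come from a projective klt pair whose dimension is the coregularity of the contraction. In coregularity two this gives the sharp bound $66$ in every dimension. The projective pair cannot always be taken log Fano: we disprove the Inductive Conjecture of Prokhorov and Shokurov in dimension three.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\NNN_d$ be the set of minimal complement indices of $d$-dimensional projective log Fano pairs with standard coefficients. Prokhorov and Shokurov \cite[Theorem 3.1]{PS} proved that a local klt Fano contraction of dimension $d$ with standard coefficients has a non-klt $n$-complement with $n\in\NNN_{d-1}$. For a non-exceptional contraction they obtained $n\in\NNN_{d-2}$, assuming their Inductive Conjecture. They also expected a finer statement, governed by the configuration of the log canonical places. In this paper we prove such a statement unconditionally, and we show that the Inductive Conjecture is false.

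The relevant invariant is the coregularity $c$, the least dimension of a stratum on a dlt model of a $\QQ$-complement. A local contraction has $c\le d-1$, and a non-exceptional one has $c\le d-2$. Our main result (Theorem~\ref{main}) produces a projective klt pair $(W,\Theta)$ of dimension $c$, with standard coefficients and with $-(K_W+\Theta)$ semiample. For even $n$, this pair has an $n$-complement if and only if the contraction has one with the prescribed log canonical places. Thus the index comes from dimension $c$, whatever $d$ is. For $c=2$ we get $n\le66$, which is sharp for every $d\ge3$. For $c=3$ we get a bound independent of $d$.

The pair $(W,\Theta)$ may be Calabi--Yau rather than log Fano, and this cannot be avoided. We prove that $44\notin\NNN_2$. We then give a non-exceptional klt log Fano threefold and a non-exceptional four-dimensional klt singularity whose only complement index up to $66$ is $44$ (Theorem~\ref{counter}). So the Inductive Conjecture fails in dimension three, and the conclusion $n\in\NNN_{d-2}$ fails for $d=4$.

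Birkar \cite{Bi} bounded complements in terms of $d$, and bounded klt complements for $\ep$-lc contractions are announced in \cite{OA1}. Moraga \cite{Mo} conjectured a bound in terms of $c$. Figueroa, Filipazzi, Moraga and Peng \cite{FFMP} found the indices for $c\le1$ and proved boundedness for $c=2$. For $c\ge3$ they deduced boundedness from the index conjecture, whose proof is announced in \cite{OA2}, together with boundedness of B-representations. For $c\ge2$ their argument, which passes through generalized pairs, does not identify the indices. Loginov \cite{Lo} recently determined the indices for surfaces. He obtained the bound $66$ for threefold germs and for non-exceptional Fano type threefolds. We use neither \cite{OA1} nor \cite{OA2}. For $c\ge4$ we reduce boundedness to dimension $c$, but we do not prove it there.

The main obstacle is monodromy: a complement on a minimal stratum need not extend, because the stratum can be linked to itself by birational maps. We overcome this with a fixed point theorem for log canonical centers.

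Section~1 collects definitions and known results. Section~2 contains the fixed point theorem, Section~3 the main result, and Section~4 its corollaries. The counterexample is in Section~5, which is independent of Sections 2--4. Two standard tools are proved in the Appendix.

\section{Preliminaries}

\subsection*{Notation}
Varieties are defined over $\CC$, and boundaries have rational coefficients. A pair $(X/Z\ni o,D)$ is a contraction $X\to Z$ with a boundary $D$, considered near the fiber over a closed point $o$. It is \emph{local} if $\dim Z>0$ and \emph{global} otherwise. We shrink $Z$ so that it is affine and all lc centers under discussion meet this fiber. An \emph{lc place} is a divisor over $X$ of log discrepancy zero. The \emph{strata} of a dlt pair $(X,B)$ are its lc centers and $X$ itself. The different on a stratum $W$ is denoted by $B_W$. The \emph{standard} coefficients form the set $\Msm=\{1-1/m\mid m\ge1\}\cup\{1\}$. They are preserved by adjunction. For the rest of the terminology see \cite{Ko2}.

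\begin{definition}
An \emph{$n$-complement} of $K+D$ is a boundary $D^+$ such that $K+D^+$ is lc, $n(K+D^+)\sim0$ and $nD^+\ge n\down D+\down{(n+1)\{D\}}$. A \emph{$\QQ$-complement} is a boundary $D^+\ge D$ such that $K+D^+$ is lc and $\QQ$-linearly trivial. The least $n$ for which an $n$-complement exists is denoted by $\compl(X,D)$. A global pair is \emph{exceptional} if all its $\QQ$-complements are klt. A local pair is exceptional if each $\QQ$-complement has at most one lc place.
\end{definition}

For standard $D$, the inequality in the definition of an $n$-complement just says $D^+\ge D$. The condition $n(K+D^+)\sim0$ says that $-nD^+$ is the divisor of a rational $n$-canonical form. This form defines the \emph{crepant transform} of $D^+$ on every birational model.

As in \cite{PS}, a \emph{log Fano} pair is a projective lc pair which has a $\QQ$-complement and for which $-(K+D)$ is nef and big. Let $\NNN_d(\Phi)$ be the set of numbers $\compl(X,D)$ for log Fano pairs of dimension $d$ with coefficients in $\Phi$. Put $\NNN_d=\NNN_d(\Msm)$. Products with $\PP^1$ show that $\NNN_d\subset\NNN_{d+1}$. Let $\MMM_c$ be the set of numbers $\compl(W,\Theta)$ for projective klt pairs of dimension $c$ with $\Theta$ standard and $-(K_W+\Theta)$ semiample.

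\begin{conjecture}[Inductive Conjecture {\cite[1.12]{PS}}]\label{ind}
A $d$-dimensional log Fano pair with coefficients in $\Phi$ which has a non-klt $\QQ$-complement has an $n$-complement, even a non-klt one, with $n\in\NNN_{d-1}(\Phi)$.
\end{conjecture}

This was proposed for $\Phi=\Msm$ and for certain larger sets $\Phi_{\mathbf m}^d$.

\begin{theorem}[{\cite[Theorem 1.1 and its proof]{Lo}}]\label{surf}
Let $(S,B)$ be a projective lc surface pair with standard coefficients which has a $\QQ$-complement. Then $\compl(S,B)$ lies in
\[
\III=\{n\mid \varphi(n)\le20,\ n\ne60\},
\]
where $\varphi$ is Euler's function. In particular $\compl(S,B)\le66$. Every element of $\III$ is the index of a klt Calabi--Yau surface pair with standard coefficients. If $(S,B)$ is not exceptional, then $\compl(S,B)\le6$.
\end{theorem}

The last assertion goes back to Shokurov \cite[2.3]{Sh}. The value $66$ is attained by $\PP^2$ with four general lines of coefficients $\frac12,\frac23,\frac{10}{11},\frac{12}{13}$. This example is due to Prokhorov; see \cite[Example 6.1]{Lo}.

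\begin{definition}
The pair $(X/Z\ni o,D)$ is \emph{of Fano type} if there is a boundary $\Delta\ge D$ such that $K+\Delta$ is klt and $-(K+\Delta)$ is nef and big over $Z$.
\end{definition}

It is equivalent to ask that $-(K+\Delta)$ be ample over $Z$. It is also equivalent to ask that $K+\Delta\sim_\QQ0$ over $Z$ with $\Delta-D$ big over $Z$. The last form shows that the property is preserved by birational contractions. On a $\QQ$-factorial variety of Fano type one can run the MMP for any divisor, nef divisors are semiample, and multisection rings are finitely generated \cite{BCHM}.

\begin{definition}[\cite{Sh}, \cite{Mo}]
The \emph{coregularity} of an lc pair $(X/Z\ni o,B)$ is the least dimension of a stratum of a dlt model which meets the fiber over $o$.
\end{definition}

The codimension of such a stratum is the largest rational rank of a quasi-monomial valuation of log discrepancy zero. Hence coregularity is invariant under crepant birational maps and crepant finite covers.

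\begin{theorem}[\cite{Ko1}, {\cite[Sect.~4.4--4.5]{Ko2}}]\label{link}
Let $(X,B)$ be dlt, let $g\colon X\to U$ be a contraction with $K+B\sim_\QQ0$ over $U$, and let $u\in U$ be a point, not necessarily closed. Consider the strata which are minimal among those whose image contains $u$. They have the same dimension and the same image, and any two are joined by a chain of strata with this image. If $U$ and these strata are points, then for even $n$ an $n$-canonical form with divisor $-nB$ has the same residue at all of them.
\end{theorem}

In particular, restricting a complement to a stratum lying over $o$ does not change its coregularity.

\begin{lemma}\label{compare}
In the setting of Theorem~\ref{link}, let $W$ be a stratum dominating $U$, and let $P\ge0$ be a $\QQ$-Cartier divisor on $U$. Then $(X,B+g^*P)$ is lc if and only if $(W,B_W+g^*P|_W)$ is lc.
\end{lemma}
\begin{proof}
One direction is adjunction. For the other, suppose that the lc threshold $t$ of $g^*P$ is less than $1$. Then $B+tg^*P$ has an lc center inside $g^*P$. Let $u$ be the generic point of its image. Apply Theorem~\ref{link} on a dlt model of $B+tg^*P$ which is an isomorphism over the generic point of $W$. It shows that $B_W+tg^*P|_W$ has an lc center inside $g^*P|_W$. So $B_W+g^*P|_W$ is not lc.
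\end{proof}

\section{Invariant centers}

In this section automorphisms are allowed to be semilinear, that is, to act nontrivially on the ground field.

\begin{theorem}\label{fixed}
Let $X$ be a projective variety of Fano type, and let $(X,B)$ be an lc pair with $K+B\sim_\QQ0$ and of coregularity $c>0$. Let $H$ be an effective ample Cartier divisor supported in $\down B$. Then some lc center of $(X,B)$ is invariant under all automorphisms of $X$ which preserve $B$ and $H$.
\end{theorem}

The triangle in $\PP^2$ shows that $c>0$ is needed. The idea is to split the sections of $mH$ into pieces which are linear systems on a minimal stratum. The pieces of nearly maximal volume then single out one lc center.

Put $d=\dim X$, $R_m=H^0(X,mH)$ and $R=\bigoplus R_m$. Valuations are evaluated on elements of $R_m$ as on sections of a line bundle. Let $(Y,B_Y)$ be a dlt model. Call a valuation $v$ \emph{maximal} if, at the generic point of a minimal stratum $W$, it is monomial in the components of $\down{B_Y}$ with $\QQ$-linearly independent weights. It then has this form on every dlt model. Its residue field is $\CC(W)$, which has transcendence degree $c$.

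Let $0\ne L\subset R_m$ be a subspace, and let $s\in L$ have the smallest value of $v$. The residues of the functions $s'/s$, $s'\in L$, define a rational map from $W$ to a projective space. If the closure of the image has dimension $c$, let $\nu_v(L)$ be the $c$-th root of its degree. Otherwise put $\nu_v(L)=0$. This number depends only on the image of $L$ in $\{v\ge v(s)\}/\{v>v(s)\}$, and it does not decrease when that image grows. Put
\[
\mu_v=\sup\{\nu_v(L)/m\mid m>0,\ 0\ne L\subset R_m\}.
\]

\begin{lemma}\label{vol}
We have $\nu_v(LL')\ge\nu_v(L)+\nu_v(L')$ and $0<\mu_v<\infty$.
\end{lemma}
\begin{proof}
On a model of $W$, the maps attached to $L$, $L'$ and $LL'$ are morphisms given by free divisors $N$, $N'$ and $N+N'$. The first two maps factor through the third. So if one of them is generically finite, its degree is at least that of the third. The first claim now follows from the Khovanskii--Teissier inequality $((N+N')^c)^{1/c}\ge(N^c)^{1/c}+(N'^c)^{1/c}$.

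Lifts of a transcendence basis of $\CC(W)$ can be written as $s_1/s_0,\dots,s_c/s_0$ with all $s_i$ in some $R_m$. Hence $\mu_v>0$. The value group has rank $d-c$, so there is $\ep>0$ such that $v$ takes at least $\ep l^{d-c}$ values on $R_l$ for $l\gg0$. Multiplying $L^k$ by elements of $R_{km}$ with distinct values, we get
\[
\dim R_{2km}\ge\ep(km)^{d-c}\bigl(\nu_v(L)^ck^c/c!+o(k^c)\bigr).
\]
Letting $k\to\infty$ bounds $\nu_v(L)/m$.
\end{proof}

\begin{proposition}\label{decomp}
Fix $m>0$ and finitely many lc places $E_j$. There is a decomposition $R_m=\bigoplus_uL_u$ with the following properties.
\begin{enumerate}
\item Every maximal valuation and every $\ord_{E_j}$ is constant on each $L_u\setminus0$. Its value on a sum $\sum s_u$ with $s_u\in L_u$ is the least of its values on the terms.
\item A maximal valuation takes different values on different summands.
\item The number $\nu_v(L_u)$ does not depend on the maximal valuation $v$.
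\end{enumerate}
\end{proposition}

Part (1) is a case of the valuative independence studied by Blum and Liu \cite{BL}. The use of a log canonical multigraded ring is in the spirit of \cite{KO}. What we need in addition is (2) and (3).

\begin{proof}
\emph{Step 1.} As $s$ runs through $R_m\setminus0$, only finitely many functions $E\mapsto\ord_Es$ occur on the set of lc places. Indeed, such a function is determined by the Newton polyhedra of $s$ at the generic points of the strata of one dlt model. In any subspace these polyhedra are constant outside finitely many proper subspaces, so the claim follows by induction on the dimension of the subspace.

Choose a section for each of these functions. Take a log resolution of $B$ and of their divisors on which all $E_j$ appear. Run the MMP to get a $\QQ$-factorial dlt model $(Y,B_Y)$. This changes nothing at the generic points of the lc centers. The variety $Y$ is of Fano type. Write $\down{B_Y}=S_1+\dots+S_N$. For $s\in R_l$ put $a(s)=(\ord_{S_i}s)_i\in\ZZ^N$. For a minimal stratum $W$, let $a_W(s)$ be the part of $a(s)$ indexed by the $S_i\supset W$.

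The equality $\mult_Ws=\sum_{S_i\supset W}\ord_{S_i}s$ holds for the chosen sections, hence for all $s\in R_m\setminus0$. So every such $s$ is a monomial times a unit at the generic point of $W$. Applying this to sums, we see that the vectors $a_W(s)$, $s\in R_m\setminus0$, are totally ordered componentwise.

\emph{Step 2.} Consider the Rees algebra
\[
\RRR=\bigoplus_{l\ge0,\ a\in\ZZ^N}\{s\in R_l\mid a(s)\ge a\}\,t^{-a}\ \subset\ R[t_1^{\pm1},\dots,t_N^{\pm1}].
\]
It is finitely generated because $Y$ is of Fano type. It is cut out of $R[t^{\pm1}]$ by the valuations $st^{-a}\mapsto\ord_{S_i}s-a_i$, so it is normal. The centers of these valuations are the prime ideals $(t_i)$.

Let $\sigma$ be an $n$-canonical form with divisor $-nB$, and let $z$ be the variable recording the degree in $R$. The form $\sigma\otimes(dz/z\wedge\bigwedge_i dt_i/t_i)^{n}$ defines the product of $(Y,B_Y)$ with $N+1$ copies of $(\PP^1,0+\infty)$. This is a proper lc pair, so its crepant transform $(\Spec\RRR,\widehat B)$ has no negative log discrepancies. Away from the divisors $(t_i)$, the divisor $\widehat B$ is the pull-back of $B$. Each $(t_i)$ has coefficient one in $\widehat B$, because its valuation is monomial in the reduced boundary of the product. Thus $(\Spec\RRR,\widehat B)$ is an lc pair. For the same reason, for each minimal stratum $W$ the center $\mathfrak P_W\subset\RRR$ of the valuation
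\[
st^{-a}\mapsto\mult_Ws-\sum_{S_i\supset W}a_i
\]
is the ideal of an lc center.

Unions of lc centers are seminormal, and their intersections are again unions of lc centers (\cite{Am}, \cite[Theorem 9.1]{Fu}). Hence every sum of ideals of lc centers is radical. By adjunction and induction, a subvariety of codimension $j$ lies on at most $j$ Cartier components of $\down{\widehat B}$ (cf.\ \cite[18.22]{Ut}). So $(t_1,\dots,t_j)$ is radical, and $t_{j+1}$ vanishes on no component of its zero set. That is, $t_1,\dots,t_N$ is a regular sequence.

It follows that the part of $\RRR$ with $l=m$ is a free graded $\CC[t]$-module. This gives a basis of $R_m$ such that each subspace $\{s\mid a(s)\ge a\}$ is spanned by basis elements. Let $L_u$ be the span of the basis elements $\theta$ with $a(\theta)=u$. By Step~1, a maximal valuation centered at $W$ is given on $R_m$ by an injective, increasing linear function of $a_W(s)$. This proves (1).

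\emph{Step 3.} Let $\theta,\theta'$ be basis elements with $a_W(\theta)=a_W(\theta')$, and let $W'$ be another minimal stratum. We may assume $a_{W'}(\theta)\le a_{W'}(\theta')$. Let $a$ be the componentwise minimum of $a(\theta)$ and $a(\theta')$, and put $M=mH-\sum a_iS_i$ on $Y$. At the generic point of each minimal stratum, one of $\theta,\theta'$ is a nonvanishing section of $M$. So the $M$-MMP is an isomorphism at the generic points of all strata. It ends with a crepant dlt model and a contraction $f$ of this model onto $\Proj A$, where $A=\bigoplus_lH^0(Y,lM)\subset\RRR$.

The ideal of $f(W)$ is $\mathfrak p_W=\mathfrak P_W\cap A$, and similarly for $W'$. By Step~2, the ideal $\mathfrak p_W+\mathfrak p_{W'}$ is radical. Its part of degree one is spanned by basis elements other than $\theta$. So it contains no power of $\theta$, and $f(W)$ meets $f(W')$. Theorem~\ref{link} gives $f(W)=f(W')$, that is, $\mathfrak p_W=\mathfrak p_{W'}$. Therefore $\theta'\notin\mathfrak p_{W'}$, which means $a_{W'}(\theta')=a_{W'}(\theta)$.

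Every $S_i$ contains a minimal stratum, so $a(\theta)=a(\theta')$. This proves (2). Now take $\theta=\theta'\in L_u$. Then $L_u\subset A_1$, and the images of $W$ and $W'$ under $L_u$ both equal the image of $f(W)=f(W')$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fixed}]
For each lc center $C$ fix an lc place $E_C$ with center $C$. For each $m$ fix a decomposition as in Proposition~\ref{decomp}. By (1) and (2), if a subspace $L$ lies in the sum of some of the $L_u$, then $\nu_v(L)\le\nu_v(L_u)$ for one of those. So $\mu=\mu_v$ does not depend on $v$, by (3).

Fix $v$. Call a homogeneous ideal $I\subset R$ \emph{light} if there are $\delta>0$ and subspaces $L_j\subset R_{m_j}\cap I^{\lceil\delta m_j\rceil}$ with $\nu_v(L_j)/m_j\to\mu$. By Lemma~\ref{vol} we may replace the $L_j$ by powers, and we may multiply two such sequences. Hence products of light ideals are light, and so is every ideal containing a power of a light ideal.

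Let $\Sigma$ be a union of lc centers with radical ideal $I_\Sigma$, where $I_\emptyset=\bigoplus_{m>0}R_m$. Call $\Sigma$ light if $I_\Sigma$ is light, and \emph{heavy} otherwise. The empty set is light because $R$ is finitely generated. A union of two light sets is light.

The set $\Supp H$ is heavy. Otherwise the ideal generated by the section $h\in R_1$ defining $H$ would be light. But if $L=h^bL'\subset R_m$ with $b\ge\delta m$, then $\nu_v(L)=\nu_v(L')\le(1-\delta)m\mu$, and $0<\mu<\infty$.

Say that $L_u\subset R_m$ is \emph{$\delta$-deep along $\Sigma$} if $\ord_{E_C}L_u\ge\delta m$ for all lc centers $C\subset\Sigma$. We claim that a nonempty $\Sigma$ is light if and only if, for some $\delta>0$, the ratios $\nu_v(L_u)/m$ of the $\delta$-deep summands have supremum $\mu$. The space $R_m\cap I_\Sigma^{\lceil\delta m\rceil}$ lies in the sum of the $\delta$-deep summands, which gives one direction. For the other, the ring
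\[
\bigoplus_{m,b\ge0}\{s\in R_m\mid\ord_{E_C}s\ge b\text{ for all }C\subset\Sigma\}
\]
is finitely generated, say in degrees $b\le b_0$. So a $\delta$-deep summand lies in $I_\Sigma^{\lceil\delta m/b_0\rceil}$. This proves the claim.

By the claim and (3), heaviness does not depend on $v$. It is therefore preserved by automorphisms.

Finally, let $\Sigma,\Sigma'$ be nonempty with $\Sigma\cap\Sigma'$ light. Then $I_\Sigma+I_{\Sigma'}$ is light. The space $R_m\cap(I_\Sigma+I_{\Sigma'})^{\lceil\delta m\rceil}$ lies in the sum of the summands which are $\delta/2$-deep along $\Sigma$ or along $\Sigma'$. By the claim, one of $\Sigma,\Sigma'$ is light. Thus an intersection of heavy sets is heavy, and there is a unique smallest heavy set. It is nonempty, irreducible and invariant.
\end{proof}

\section{Fano contractions}

\begin{theorem}\label{main}
Let $(X/Z\ni o,D)$ be a pair of Fano type with standard coefficients, and let $B$ be a $\QQ$-complement of coregularity $c$. In the local case assume that some lc center of $B$ lies in the fiber over $o$. Then there is a projective klt pair $(W,\Theta)$ of dimension $c$, with $\Theta$ standard and $-(K_W+\Theta)$ semiample, such that for every even $n$ the following are equivalent:
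\begin{enumerate}
\item $K_W+\Theta$ has an $n$-complement;
\item $K_X+D$ has an $n$-complement whose lc places include those of $B$.
\end{enumerate}
Moreover, the same coregularities occur among the complements in (1) and in (2).
\end{theorem}

The parity is needed. A Du Val singularity of type $D_m$ has a $2$-complement of coregularity zero, but no such $1$-complement.

We lower the dimension in two ways. As long as some lc center does not dominate the anticanonical model, we restrict to a plt blow-up, as in \cite{PS} and \cite{Bi}. After that we use Mori fiber spaces and Theorem~\ref{fixed}. To keep track of complements, put
\[
\CCC(X,\Theta)=\{(n,e)\mid n\text{ is even and }K+\Theta\text{ has an $n$-complement of coregularity }e\}.
\]
Crepant birational pairs with standard coefficients have the same set $\CCC$. Call $(X/Z\ni o,\Theta)$ \emph{prepared} if it is lc, $\Theta$ is standard, $-(K+\Theta)$ is nef over $Z$, and $(X/Z\ni o,\{\Theta\})$ is of Fano type.

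\begin{lemma}\label{prepare}
In the setting of Theorem~\ref{main} there is a prepared pair $(X'/Z\ni o,\Theta')$, birational to $X$ over $Z$, with the same lc places as $B$. Its $n$-complements are exactly the crepant transforms of those in (2).
\end{lemma}
\begin{proof}
Let $(Y,B_Y)$ be a $\QQ$-factorial dlt model of $(X,B)$. Let $\Theta_Y\le B_Y$ have coefficient one along $\down{B_Y}$ and agree with $D$ elsewhere. It has the same lc places as $B$, and its complements are the crepant transforms of those in (2). Take $\Delta\ge D$ as in the definition of Fano type. The crepant pull-back of $(1-s)B+s\Delta$, for $0<s\ll1$, shows that $(Y,\{\Theta_Y\})$ is of Fano type.

Run the MMP over $Z$ for $-(K_Y+\Theta_Y)\sim_\QQ B_Y-\Theta_Y\ge0$. It ends with a pair $(X',\Theta')$ with $-(K+\Theta')$ nef over $Z$. On a common resolution, the pull-back of $K+\Theta'$ lies between those of $K_Y+\Theta_Y$ and $K_Y+B_Y$. So $\Theta'$ is lc with the required lc places, and its complements transform to complements of $K_Y+\Theta_Y$. The converse follows by pushing forward.
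\end{proof}

\begin{proposition}\label{vertical}
Let $(X/Z\ni o,\Theta)$ be prepared. Assume one of the following:
\begin{enumerate}
\item the pair is local, and some lc center lies over $o$;
\item the pair is global, and some lc center does not dominate the base of the contraction defined by $-(K+\Theta)$.
\end{enumerate}
Then there is a prepared global pair $(S,\Theta_S)$ of dimension $\dim X-1$ with $\CCC(S,\Theta_S)=\CCC(X,\Theta)$.
\end{proposition}
\begin{proof}
In case (1), let $P$ be the pull-back of a general hyperplane section of $Z$ through $o$. In case (2), let $P\sim_\QQ-(K+\Theta)$ be an effective divisor containing the given center. In both cases the lc centers inside $P$ lie over $o$.

Choose a klt boundary $\Delta\ge\{\Theta\}$ with $A=-(K+\Delta)$ ample. Lemma~\ref{tie} gives an lc boundary $\Gamma\ge\{\Theta\}$ with a unique lc place $S$. This is an lc place of $\Theta$ lying over $o$. The divisor
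\[
-(K+\Gamma)\sim_\QQ-(1-\eta)(K+\Theta)-tP+(\eta-\ep)A
\]
is ample over $Z$.

If $S$ is a divisor on $X$, put $Y=X$ and $\Gamma_Y=\Gamma$. Otherwise let $g\colon Y\to X$ extract only $S$, with $-S$ relatively ample (\cite[1.4.3]{BCHM}, \cite[1.39]{Ko2}). In this case put
\[
\Gamma_Y=S+g_*^{-1}\bigl((1-s)\Gamma+s\Delta\bigr),\qquad 0<s\ll1.
\]
Let $\Theta_Y$ be the crepant pull-back of $\Theta$. In both cases $K_Y+\Gamma_Y$ is plt and anti-ample over $Z$, with $\down{\Gamma_Y}=S$ and $\Gamma_Y\ge S+\{\Theta_Y\}$.

Let $\Theta_S$ and $\Gamma_S$ be the differents on $S$. Then $K_S+\Gamma_S$ is klt and anti-ample. A prime divisor of $S$ with coefficient less than one in $\Theta_S$ lies on no other component of $\down{\Theta_Y}$. Hence $\Gamma_S\ge\{\Theta_S\}$, and $(S,\Theta_S)$ is prepared. Complements restrict to $S$ by adjunction, and they extend from $S$ by Proposition~\ref{extend}. Their coregularity is preserved by Theorem~\ref{link}.
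\end{proof}

The next step needs no Fano type assumption.

\begin{proposition}\label{horizontal}
Let $(X,\Theta)$ be a projective lc pair with standard coefficients, and let $X\to V$ be a contraction. Assume that $-(K+\Theta)$ is $\QQ$-linearly equivalent to the pull-back of an ample $\QQ$-divisor on $V$, and that every lc center dominates $V$. If $(X,\Theta)$ is not klt, then there is a pair of smaller dimension with the same properties over $V$ and with the same set $\CCC$.
\end{proposition}
\begin{proof}
Pass to a $\QQ$-factorial dlt model and put $T=\down\Theta$. For small $\ep>0$, the divisor $K+\Theta-\ep T$ is klt and is not pseudo-effective over $V$. Its MMP over $V$ is crepant for $K+\Theta$. So we may assume that there is a Mori fiber space $g\colon X\to U$ over $V$, with $T$ ample over $U$ and $K+\Theta-\ep T$ klt.

Let $F$ be the generic fiber, a variety over $k=\CC(U)$. Suppose that the divisor of a rational $n$-canonical form $\sigma$ on $X$ equals $-n\Theta$ on $F$. Since $K+\Theta\sim_\QQ0$ over $U$, we have
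\begin{equation}\label{vert}
\dv\sigma=-n(\Theta+g^*P)
\end{equation}
for a $\QQ$-Cartier divisor $P$ on $U$. Every $n$-complement is of this form, because an effective numerically trivial divisor on $F$ is zero.

Let $q$ be the least positive integer with $q(K_F+\Theta_F)\sim0$, and let $\omega$ be a $q$-canonical form on $F$ with divisor $-q\Theta_F$. Let $\pi\colon\widetilde F\to F_{\bar k}$ be the cyclic cover of degree $q$ on which $\omega$ becomes a $q$-th power $\widetilde\omega^q$. Since $\Theta$ is standard,
\[
K_{\widetilde F}=\pi^*(K_F+\{\Theta_F\}),\qquad \dv\widetilde\omega=-\widetilde T,
\]
where $\widetilde T=\pi^*T$ is reduced and ample. The boundary $(1-\ep)\widetilde T$ shows that $\widetilde F$ is of Fano type. As $\bar k$ is abstractly isomorphic to $\CC$, the previous sections apply to $(\widetilde F,\widetilde T)$.

\smallskip
\emph{Case (A): $(\widetilde F,\widetilde T)$ has positive coregularity.} By Theorem~\ref{fixed}, some lc center $\widetilde C$ is invariant under the Galois group of $\widetilde F$ over $F$. So $\widetilde C$ is the whole preimage of an lc center $C$ of $(X,\Theta)$.

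Work on an affine neighborhood of the generic point of $C$ on which all lc centers contain $C$. Apply Lemma~\ref{tie} with $\Delta=\Theta-\ep T$ and with a general Cartier divisor through $C$. We get an lc boundary $\Gamma\ge\{\Theta\}$ whose only lc place $E$ is an lc place of $\Theta$ with center $C$.

The crepant pull-back of $\Gamma$ to $\widetilde F$ is effective. Its lc places are the finitely many divisors above $E$, and all of them have center $\widetilde C$. On a dlt model they are disjoint divisors, since otherwise there would be infinitely many lc places. By the Connectedness Lemma \cite[17.4]{Ut}, there is exactly one divisor above $E$.

Replace $X$ by a dlt model on which $E$ appears. The generic fiber $E_k$ is geometrically irreducible, so $E\to U$ is a contraction. We claim that the index $q'$ of $K_E+\Theta_E$ on $E_k$ equals $q$. It divides $q$. Let $\omega_0$ be a top form on $F$ with a simple pole along $E$. The cover $\pi$ is obtained by taking a $q$-th root of $\omega/\omega_0^q$, which is a unit along $E$. The residue of this unit is a $(q/q')$-th power in the function field of $E_{\bar k}$. Since there is only one divisor above $E$, we get $q'=q$.

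Let $\Theta_E^+$ be an $n$-complement of $K_E+\Theta_E$. It agrees with $\Theta_E$ on $E_k$, so $q$ divides $n$. On $E_k$, the form defining $\Theta_E^+$ differs from $\Res_E\omega^{n/q}$ by a factor in $k$. So it is the residue of a form $\sigma$ as in \eqref{vert}. Then $\Theta_E^+=\Theta_E+g^*P|_E$, and hence $P\ge0$. By Lemma~\ref{compare}, $\Theta+g^*P$ is an $n$-complement on $X$.

Conversely, complements restrict to $E$, and restriction preserves coregularity. The lc centers of $(E,\Theta_E)$ are lc centers of $(X,\Theta)$, so they dominate $V$. Thus $(E,\Theta_E)$ is the required pair.

\smallskip
\emph{Case (B): $(\widetilde F,\widetilde T)$ has coregularity zero} (cf.\ \cite{FMM}). By Theorem~\ref{link}, the form $\widetilde\omega^2$ has the same nonzero residue at all zero-dimensional lc centers of an equivariant log resolution. The deck group of $\pi$ permutes these points, so it fixes $\widetilde\omega^2$. Hence $q\le2$.

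Replace $X$ by a dlt model. It has a stratum $W$ for which $\rho=g|_W$ is generically finite onto $U$. The residues of the form $\omega_2=\omega^{2/q}$ at the zero-dimensional strata of $F_{\bar k}$ coincide. Their common value is Galois invariant, so it lies in $k$. Rescale $\omega_2$ so that this value is $1$.

For even $n$, the forms in \eqref{vert} are exactly the forms $\sigma=\omega_2^{n/2}\otimes g^*\tau$, where $\tau$ is a rational $n$-canonical form on $U$. They satisfy $\Res_W\sigma=\rho^*\tau$. The divisor $\Theta_U=-\frac1n\dv\tau-P$ does not depend on $n$ or $\tau$. We have
\[
K_W+\Theta_W=\rho^*(K_U+\Theta_U),\qquad K_X+\Theta\sim_\QQ g^*(K_U+\Theta_U).
\]
So $(U,\Theta_U)$ is lc, and its lc centers dominate $V$.

Let $\theta$ be the coefficient of a prime divisor in $\Theta_U$. Take a divisor of $W$ above it, with coefficient $\theta'$ in $\Theta_W$ and with ramification index $e$. Then $1-\theta=(1-\theta')/e$. Hence $\Theta_U$ is standard.

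Let $P\ge0$. By Lemma~\ref{compare}, $\Theta+g^*P$ is lc if and only if $\Theta_W+\rho^*P$ is lc, that is, if and only if $\Theta_U+P$ is lc. In that case the three complements have the same coregularity. Thus $(U,\Theta_U)$ is the required pair.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Start with the pair $(X',\Theta')$ of Lemma~\ref{prepare} and apply Proposition~\ref{vertical} as long as possible. In the local case it applies at least once. We reach a global pair which satisfies the assumptions of Proposition~\ref{horizontal} over its anticanonical model. Apply that proposition until the pair is klt.

The result is a klt pair $(W,\Theta)$ with $-(K_W+\Theta)$ semiample and $\CCC(W,\Theta)=\CCC(X',\Theta')$. The largest coregularity in $\CCC(X',\Theta')$ is $c$, attained by $B$. The largest in $\CCC(W,\Theta)$ is $\dim W$, attained by a general $\QQ$-complement. So $\dim W=c$.
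\end{proof}

\section{Indices of complements}

In the first three corollaries, $(X/Z\ni o,D)$ is a $d$-dimensional pair of Fano type with standard coefficients, and $c$ is the least coregularity of its $\QQ$-complements.

\begin{corollary}\label{index}
There is an $n$-complement of coregularity $c$ with $n=\operatorname{lcm}(2,m)$ for some $m\in\MMM_c$. The least even index of a complement of coregularity $c$ equals the least even complement index of some exceptional $c$-dimensional pair $(W,\Theta)$ as in Theorem~\ref{main}. In the local case $c\le d-1$, and $c\le d-2$ if the pair is not exceptional.
\end{corollary}
\begin{proof}
Let $B$ be a $\QQ$-complement of coregularity $c$. In the local case, some lc center of $B$ lies over $o$. Otherwise, add to $B$ the pull-back of a general hyperplane section through $o$, with coefficient equal to its lc threshold. This creates an lc center inside the added divisor. By Theorem~\ref{link}, each old minimal stratum then contains a smaller stratum, contrary to the choice of $c$. In particular $c\le d-1$.

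If $c=d-1$ in the local case, this applies to every non-klt $\QQ$-complement. Its lc places are disjoint divisors on a dlt model. By Theorem~\ref{link} they are joined by strata lying over $o$, so there is only one. Thus the pair is exceptional.

Now choose $B$ of coregularity $c$ with the least possible even index, and apply Theorem~\ref{main}. All complements in (2) have coregularity $c$. So all $\QQ$-complements on $W$ are klt, and the assertions follow.
\end{proof}

\begin{corollary}
If $c\le2$, there is an $n$-complement of coregularity $c$ with $\varphi(n)\le20$ and $n\ne60$. In particular $n\le66$, and for $c=2$ this bound is attained by local pairs in every dimension $d\ge3$. If $c=3$, there is an $n$-complement of coregularity $3$ with $n$ bounded independently of $d$.
\end{corollary}
\begin{proof}
The set $\III$ is closed under $m\mapsto\operatorname{lcm}(2,m)$, so the first claim follows from Theorem~\ref{surf}. For sharpness, let $(\PP^2,\Delta)$ be Prokhorov's pair and consider its product with $\mathbb A^{d-2}$ over $\mathbb A^{d-2}\ni0$. Complements restrict to a general fiber, so their index is at least $66$. The coordinate hyperplanes give $c\le2$. We cannot have $c\le1$, since $\MMM_1=\{1,2,3,4,6\}$.

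Finally, projective lc threefold pairs with standard coefficients which have a $\QQ$-complement have one of bounded index \cite{FMX}. So $\MMM_3$ is finite.
\end{proof}

\begin{corollary}
We have $\MMM_c\subset\NNN_{c+1}$. There is also an $n$-complement of coregularity $c$ with $n\in\NNN_{c+2}$. Thus the conclusion $n\in\NNN_{d-2}$ of \cite[Theorem 3.1]{PS} holds unconditionally if $c\le d-4$, and up to a factor $2$ if $c=d-3$.
\end{corollary}
\begin{proof}
Let $(W,\Theta)$ be klt with $-(K_W+\Theta)$ semiample, and let $A$ be an ample line bundle on $W$. Equip $\PP_W(\mathcal O\oplus A)$ with the pull-back of $\Theta$ plus the negative section. This is a log Fano pair. It has the same complement indices as $W$: in one direction restrict to the negative section, and in the other pull back and add a positive section. This proves the first claim.

For the second, apply the same construction to the product of $(W,\Theta)$ with $\bigl(\PP^1,\frac12(P_1+\dots+P_4)\bigr)$. The complement indices of this product are the even complement indices of $W$.
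\end{proof}

In the remaining non-exceptional case, $c=d-2$, that conclusion fails for $d=4$ by Theorem~\ref{counter}.

\begin{corollary}
Let $(X,\Theta)$ be a projective lc pair of coregularity $c$, with standard coefficients and $K+\Theta\sim_\QQ0$. Then there is a klt Calabi--Yau pair $(W,\Theta_W)$ of dimension $c$ with standard coefficients such that, for even $n$,
\[
n(K_X+\Theta)\sim0\iff n(K_W+\Theta_W)\sim0.
\]
For $c=2$, the set of indices of such pairs $(X,\Theta)$ is exactly $\III$, in every dimension $d\ge2$.
\end{corollary}
\begin{proof}
Apply Proposition~\ref{horizontal} repeatedly with $V$ a point. For $c=2$ use Theorem~\ref{surf}, and note that $\III$ is closed under taking divisors. Products with copies of $(\PP^1,0+\infty)$ realize all of $\III$.
\end{proof}

\section{The Inductive Conjecture}

\begin{theorem}\label{counter}
Let $\Msm\subset\Phi\subset\Msm\cup[\frac{66}{67},1]$. There exist
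\begin{enumerate}
\item a non-exceptional projective klt threefold $(X,D)$ with $-(K+D)$ ample, and
\item a non-exceptional four-dimensional klt singularity $(Z\ni o,D_Z)$,
\end{enumerate}
both with standard coefficients, which have no $n$-complement with $n\in\NNN_2(\Phi)$. In particular, Conjecture~\ref{ind} is false for $d=3$.
\end{theorem}

The sets $\Phi_{\mathbf m}^d$, $d\ge3$, of \cite{PS} lie in this range, because $66\in\NNN_2$. The theorem rests on the following fact about surfaces.

\begin{proposition}\label{44}
Let $(S,B)$ be a projective lc surface pair with standard coefficients and $\compl(S,B)=44$. Then there is only one $\QQ$-divisor $\Theta\ge B$ with $K+\Theta\sim_\QQ0$. In particular, $-(K+B)$ is not big.
\end{proposition}

The proof follows the plan used by Loginov for the index $66$ \cite[Sect.~2--5]{Lo}. For $44$, elliptic surfaces with multiple fibers need a different argument. For this reason we extend his Lemma~2.4 to forms with poles.

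By Theorem~\ref{surf}, the pair $(S,B)$ is exceptional. Fix a $44$-complement $\Theta$. Every $\Theta'\ge B$ with $K+\Theta'\sim_\QQ0$ is klt, since otherwise the segment from $\Theta$ to $\Theta'$ would contain a non-klt $\QQ$-complement. For a prime divisor $E$ on $S$, write its coefficients in $B$ and in $\Theta$ as $1-1/m_E$ and $1-a_E$. Thus $0<a_E\le1/m_E$.

Let $\widetilde S\to S$ be the normal cyclic cover on which the form defining $\Theta$ becomes a power $\omega^{44}$. By minimality it has degree $44$. Its group $G$ acts on $\omega$ by a faithful character $\chi$. The ramification index $e$ of a divisor $\widetilde E$ above $E$ is the denominator of $a_E$, and $\ord_{\widetilde E}\omega+1=ea_E$.

\begin{lemma}\label{poles}
Let $\alpha\ne0$ be a rational $2$-form on $\widetilde S$ on which $G$ acts by a character other than $\chi$. Then $\alpha$ has a multiple pole, or a simple pole along a divisor on which $\omega$ does not vanish.
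\end{lemma}
\begin{proof}
Suppose not, and write the character as $\chi^{j+1}$ with $0<j<44$. The $j$-canonical form $\omega^{j+1}/\alpha$ descends to $S$. Write its divisor as $-j\Theta'$, and let $1-a'_E$ be the coefficient of $E$ in $\Theta'$. Then
\[
ja'_E=(j+1)a_E-\frac{\ord_{\widetilde E}\alpha+1}{e}\le\frac{j+1}{m_E}.
\]
Equality would force $\ord_{\widetilde E}\alpha=-1$ and $a_E=1/m_E$. The latter gives $\ord_{\widetilde E}\omega=0$, and this case is excluded. Since $ja'_E$ is an integer, we get $a'_E\le1/m_E$. So $\Theta'\ge B$ is a $j$-complement, a contradiction.
\end{proof}

\begin{lemma}
The surface $\widetilde S$ is birational to a K3 surface.
\end{lemma}
\begin{proof}
Since $\Theta$ is klt, $\omega$ is regular on a resolution. Suppose that $\phi\omega$ is regular for some $\phi\in\CC(S)$. As $\ord_{\widetilde E}\omega<e$, the function $\phi$ has no poles, so it is constant. Together with Lemma~\ref{poles} this gives $p_g=1$.

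The group $G$ acts biregularly on the smooth minimal model $Y$. The space $H^2(Y,\QQ)$ contains an invariant ample class. It also contains a subspace of dimension $\varphi(44)=20$ on which a generator of $G$ has primitive $44$-th roots of unity as eigenvalues. Noether's formula gives $21\le b_2(Y)=22-8q(Y)-K_Y^2$. So $q(Y)=0$ and $K_Y^2\le1$.

Suppose $K_Y^2=1$. We argue as in \cite[Proposition 4.1]{Lo}. The involution in $G$ has trace $-19$ on $H^2$, and its invariant classes are multiples of $K_Y$. Let its fixed locus consist of a curve $R$ and $k$ isolated points. The holomorphic and topological Lefschetz formulas give
\[
k-K_Y\cdot R=0,\qquad k-K_Y\cdot R-R^2=-17.
\]
Hence $17=R^2=(K_Y\cdot R)^2$, which is impossible.

Suppose $\kappa(Y)=1$. Then $Y$ is elliptic over $\PP^1$, and $\dv\omega=\sum(m_i-1)F_i\ne0$, where the $m_iF_i$ are the multiple fibers. The group $G$ acts nontrivially on $\PP^1$, because it cannot act on the regular $1$-form of a genus one curve by a character of order $44$. Consider the functions on $\PP^1$ whose only poles are simple and lie at the images of the $F_i$. They generate $\CC(\PP^1)$, so among them is an eigenfunction $\phi$ with nontrivial character. We have $\dv(\phi\omega)\ge-\sum F_i$, and the curve $\sum F_i$ is at worst nodal. So on every model $\phi\omega$ has at most simple poles, and only along divisors on which $\omega$ vanishes. This contradicts Lemma~\ref{poles}.

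Therefore $\kappa(Y)=0$, $p_g=1$ and $q=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{44}]
Up to isomorphism there is one K3 surface with a cyclic group of order $44$ acting faithfully on its $2$-form (\cite{MO}, \cite{Br}). It is
\[
y^2=x^3+x+t^{11},\qquad(x,y,t)\mapsto(-x,\,iy,\,e^{\pi i/11}t),\qquad\omega=dx\wedge dt/y.
\]
The monomials $(y^2:x^3:x:t^{11})$ identify the quotient birationally with a plane in $\PP^3$. The coordinate hyperplanes cut out four general lines $L_1,\dots,L_4$. The form $\omega$ is a constant multiple of $y^5x^{-3}t^{-10}\,d(x^3/y^2)\wedge d(x/y^2)$. So the crepant transform of $\Theta$ on the plane is
\[
\sum\Bigl(1-\frac{w_i}{44}\Bigr)L_i,\qquad w=(22,13,5,4).
\]

Let $E$ be a prime divisor on $S$. Its log discrepancy for $(\PP^2,\sum L_i)$ is a nonnegative integer, and $a_E$ is this integer plus $\frac1{44}\sum w_i\ord_EL_i$. Since $a_E\le1/m_E$, there are two possibilities. In the first, $E$ is a plane curve other than the $L_i$, and $m_E=1$. In the second, $E$ is one of the $L_i$ or a monomial valuation at a crossing of two of them. In the second case put $r=m_E(\ord_EL_1,\dots,\ord_EL_4)$. This vector has at most two nonzero entries, and $r\cdot w\le44$. Let $b$ be the smaller of the two entries, or $0$ if $E$ is a line. For a plane curve $C$ other than the $L_i$, B\'ezout's theorem applied to the two lines gives
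\begin{equation}\label{bez}
m_E\ord_EC\le b\deg C.
\end{equation}

\emph{Step 1. Every irreducible plane curve $C$ other than the $L_i$ appears on $S$.} Otherwise consider
\[
\tfrac12L_1+\tfrac34L_2+L_3+L_4-\tfrac1{4\deg C}\,C.
\]
This divisor has degree $3$ and is not klt. By \eqref{bez}, its crepant transform on $S$ is $\ge B$ provided that $2r_1+r_2+b\le4$ for all the vectors $r$. This follows from $r\cdot w\le44$. Indeed, if $r_1=2$, then $r_2=b=0$. If $r_1=1$, then $r_2,b\le1$. If $r_1=0$, then $r_2=3,2,1,0$ gives $b\le1,2,1,4$ respectively. We have contradicted exceptionality.

\emph{Step 2. The vectors $(2,0,0,0)$, $(0,0,0,11)$, $(0,3,1,0)$ and $(0,0,8,1)$ all occur.} Let $u\in\ZZ_{\ge0}^4$ have sum $j$ with $0<j<44$. The crepant transform of $\sum(1-u_i/j)L_i$ is not a $j$-complement of $K+B$. So $r\cdot u\ge j+1$ for some $r$. We use this four times.
\begin{itemize}
\item For $u=(1,0,0,0)$ we get $r=(2,0,0,0)$.
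\item For $u=(5,3,1,1)$ we have $w=4u+(2,1,1,0)$. So $r=(0,0,0,11)$.
\item For $u=(13,8,3,2)$ we have $3w=5u+(1,-1,0,2)$. So $r_2\ge3$, and then $r=(0,3,1,0)$.
\item For $u=(17,10,4,3)$ put $u'=w-u=(5,3,1,1)$. Then $r\cdot u'\le9$ and $u=4u'-(3,2,0,1)$. So $r\cdot u'=9$ and $3r_1+2r_2+r_4\le1$. Since $r_3\le8$, we get $r=(0,0,8,1)$.
\end{itemize}

\emph{Step 3.} Let $\Theta'\ge B$ satisfy $K+\Theta'\sim_\QQ0$. Write its crepant transform on the plane as $\sum(1-x_i)L_i+\Gamma$, where no $L_i$ is a component of $\Gamma$. By Step~1, $\Gamma\ge0$. Put $\gamma=\deg\Gamma=\sum x_i-1$. Step~2 and \eqref{bez} give
\[
2x_1\le1,\qquad3x_2+x_3\le1+\gamma,\qquad8x_3+x_4\le1+\gamma,\qquad11x_4\le1.
\]
Adding these with weights $\frac12,\frac13,\frac1{12},\frac1{12}$ gives $1+\gamma\le1+\frac5{12}\gamma$. So $\gamma=0$, and all four inequalities are equalities. Hence $x_i=w_i/44$ and $\Theta'=\Theta$.
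\end{proof}

\begin{proof}[Proof of Theorem~\ref{counter}]
Let $(S,B)$ be a log Fano surface with coefficients in $\Phi$. Lower its non-standard coefficients to $\frac{66}{67}$. The surface is $\QQ$-factorial along $B$, so we get an lc pair $(S,B')$. It has a $\QQ$-complement, and $-(K+B')$ is big. For $n\le66$ the two pairs have the same $n$-complements. By Theorem~\ref{surf} and Proposition~\ref{44},
\[
\NNN_2(\Phi)\subset\{1,\dots,66\}\setminus\{44\}.
\]

Let $V\subset\CC^5$ be the isolated singularity defined by
\[
f=x_1^2+x_2^3+x_2x_3^8+x_3x_4^{11}+x_5^{67}.
\]
The polynomial $f$ has degree $1$ for the weights $(\frac12,\frac13,\frac1{12},\frac1{12},\frac1{67})$. The generator $\Omega=\Res(dx/f)$ of the canonical sheaf has weight $\frac1{67}>0$, so $V$ is klt. Let $G_0$ be the finite group of diagonal matrices fixing $f$. Put
\[
Z=V/G_0,\qquad X=(V\setminus0)/(\CC^*\cdot G_0),
\]
with the standard boundaries $D_Z$ and $D$ given by the stabilizers of divisors. Both pairs are klt, and $-(K_X+D)$ is ample.

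An $n$-complement of either pair pulls back to $\frac1n\dv h$ on $V$, where $h$ is regular at $0$ and $h\Omega^{-n}$ is $G_0$-invariant. For $X$, the function $h$ is homogeneous of weight $n/67$. For $Z$, log canonicity at the weighted blow-up shows that $h$ has weighted order at most $n/67$. In both cases some monomial $x^e$ of weight at most $n/67$ has the same $G_0$-character as $(x_1\cdots x_5)^n$. The characters trivial on $G_0$ are generated by the five monomials of $f$. Therefore
\[
e=(n-2k_1,\ n-3k_2-k_3,\ n-8k_3-k_4,\ n-11k_4,\ n-67k_5)
\]
with integers $k_i$, and the condition on the weight reads $\sum k_i\ge n$.

Let $n\le66$. Then $k_5\le0$. Moreover,
\[
n-(k_1+k_2+k_3+k_4)=\tfrac12e_1+\tfrac13e_2+\tfrac1{12}e_3+\tfrac1{12}e_4\ge0.
\]
So $e_1=\dots=e_4=0$, which gives $(k_1,\dots,k_4)=\frac n{44}(22,13,5,4)$. Hence $n=44$, and neither pair has a complement with index in $\NNN_2(\Phi)$.

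Finally, take $h=x_5^{44}$. The divisor $\{x_5=0\}$ is smooth on $V\setminus0$. On the weighted blow-up it has orbifold normal crossings with the exceptional divisor, whose log discrepancy for the pair $(V,\{x_5=0\})$ is zero. So $h$ defines a non-klt $44$-complement on $X$, and a $44$-complement with at least two lc places on $Z$. Thus neither pair is exceptional.
\end{proof}

\section{Appendix}

The first statement is the usual tie-breaking argument.

\begin{lemma}\label{tie}
Let $X$ be quasi-projective, let $(X,\Theta)$ be lc and $(X,\Delta)$ klt, and let $A$ be an ample $\QQ$-divisor. Let $P\ge0$ be a $\QQ$-Cartier divisor containing an lc center of $\Theta$. Then there are arbitrarily small positive rational numbers $t,\eta,\ep$ with $\ep<\eta$, and an effective $A'\sim_\QQ A$, such that
\[
\Gamma=(1-\eta)\Theta+\eta\Delta+tP+\ep A'
\]
is lc with exactly one lc place. This place is an lc place of $\Theta$, and its center lies in $P$.
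\end{lemma}
\begin{proof}
Take a log resolution $h$ with an effective snc $\QQ$-divisor $F$ such that $h^*A-F$ is ample. We arrange that $F$ contains all exceptional divisors and the proper transform of $\Theta+\Delta+P$. The lc threshold of $P$ for the klt boundary $(1-\eta)\Theta+\eta\Delta$ is $O(\eta)$. So for small $\eta$, the components of $F$ computing it are lc places of $\Theta$ centered in $P$. Let $A'$ be the push-forward of $F$ plus a general effective divisor $\QQ$-linearly equivalent to $h^*A-F$. Take $\ep\ll\eta$, and let $t$ be the threshold of $P$ after adding $\ep A'$. For a general small perturbation of the coefficients of $F$, exactly one of those components computes $t$.
\end{proof}

The second is a variant of \cite[Proposition 6.2]{PS} and \cite[Proposition 6.7]{Bi}, proved in the same way.

\begin{proposition}\label{extend}
Let $(Y/Z\ni o,\Theta)$ be an lc pair with standard coefficients and with $-(K+\Theta)$ nef over $Z$. Let $S$ be a component of $\down\Theta$ lying over $o$. Assume that there is a plt boundary $\Gamma\ge S+\{\Theta\}$ with $\down\Gamma=S$ and $-(K+\Gamma)$ ample over $Z$. Then every $n$-complement $\Theta_S^+$ of $K_S+\Theta_S$ extends to an $n$-complement of $K+\Theta$.
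\end{proposition}
\begin{proof}
Let $h\colon Y'\to Y$ be a log resolution. Let $S'$ be the proper transform of $S$, and write the crepant pull-backs of $\Theta$ and $\Gamma$ as $S'+\Theta'$ and $S'+\Gamma'$. Put $J=\down{n\Theta'+\Gamma'}$ and $N=-n(K_{Y'}+S')-J$. Then
\[
N-S'=K_{Y'}+\lceil-nh^*(K+\Theta)-h^*(K+\Gamma)\rceil.
\]
By Kawamata--Viehweg vanishing, the map $H^0(Y',N)\to H^0(S',N|_{S'})$ is surjective.

Let $\Theta^+_{S'}$ be the crepant pull-back of $\Theta_S^+$. The divisor $n\Theta^+_{S'}$ is integral and at least $n\Theta'|_{S'}$, and the coefficients of $\Gamma'$ are less than one. So $n\Theta^+_{S'}-J|_{S'}$ is an effective member of $|N|_{S'}|$. Lift it to $\Xi\in|N|$, and put $\Theta^+=S+\frac1nh_*(J+\Xi)$. Then $n(K+\Theta^+)\sim0$, and the different of $\Theta^+$ on $S$ is $\Theta_S^+$. We have $\Theta^+\ge\Theta$, because $\Gamma\ge\{\Theta\}$ and $\down{(n+1)\theta}\ge n\theta$ for standard $\theta$.

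For $0<s<1$, the divisor $K+(1-s)\Theta^++s\Gamma$ is anti-ample over $Z$. It is plt near $S$ by inversion of adjunction \cite[17.6]{Ut}. By the Connectedness Lemma \cite[17.4]{Ut}, it is plt near the whole fiber over $o$. Letting $s\to0$ shows that $K+\Theta^+$ is lc there.
\end{proof}

\end{document}
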